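\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Cs}{\C^{\times}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\hS}{\widehat{S}}

\begin{document}

\title{On the classification of elementary symplectic resolutions in dimension at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

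\begin{abstract}
We study conical symplectic resolutions with second Betti number one, of weight two and without linear functions. In any dimension, such a resolution gives rise either to a Fano manifold with an acyclic symplectic vector bundle, or to a linearly normal isotropic submanifold of projective space. As a consequence, we classify these resolutions in dimension at most six. There are exactly eight, of which five have dimension six. One of the five is a partial compactification of the cotangent bundle of the quintic del Pezzo threefold. The same list describes every birational contraction of a projective hyperk\"ahler sixfold near a fibre with second Betti number one.
\end{abstract}
\maketitle

\section{Introduction}

Symplectic resolutions are rare, and one would like to have a list of them. For linear quotients $V/G$, Bellamy and Schedler \cite{BS} treated most of the imprimitive groups by examining the singularities of a partial resolution, and the problem was later reduced to finitely many groups in dimension four \cite{BST1,BST2}. That work starts from Cohen's list of symplectic reflection groups. For symplectic singularities in general there is no list to start from, and the natural first case is that of Picard number one. In this paper we settle that case in dimension at most six. The main step is to reduce it to two problems in classical projective geometry.

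To state the result we need some terminology. Let $\pi : Y \to X = \Spec R$ be a projective symplectic resolution of a conical symplectic variety, so that $R = \bigoplus_{k \ge 0} R_k$ and $R_0 = \C$. We call $\pi$ \emph{standard} if the symplectic form $\omega$ has weight two and $R_1 = 0$. This is a common normalization; see \cite{KMP}. It holds for $V/G$ whenever $V^G = 0$, and it holds for any resolution of weight one once the grading is doubled. We call $\pi$ \emph{elementary} if $b_2(Y) = 1$. The following are standard and elementary:
\begin{itemize}
\item The cotangent bundles $T^*\PP^n$ and $T^*Q^3$, where $Q^3$ is the smooth quadric threefold.
\item The Hilbert scheme $\Hilb^m_0$ of $m \ge 2$ points in $\C^2$ with centre of mass zero. It resolves $(\mathfrak{h} \oplus \mathfrak{h}^*)/S_m$.
\item The moduli space $\mathsf{M}_0(2,2)$ of framed torsion free sheaves on $\PP^2$ of rank two with $c_2 = 2$, modulo translations \cite{Nak}.
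\item A resolution $\mathsf{Y}(V_5)$ of $\Spec \cO(T^*V_5)$, where $V_5$ is the quintic del Pezzo threefold. We construct it in Proposition \ref{prop:V5}.
\end{itemize}
Our main result is that, up to dimension six, there are no others.

\begin{theorem}\label{thm:main}
Let $\pi : Y \to X$ be a standard elementary symplectic resolution with $\dim X \le 6$. Then $\pi$ is isomorphic, compatibly with the gradings, to exactly one of
\[
T^*\PP^1; \qquad T^*\PP^2, \ \Hilb^3_0; \qquad T^*\PP^3, \ T^*Q^3, \ \mathsf{Y}(V_5), \ \Hilb^4_0, \ \mathsf{M}_0(2,2).
\]
\end{theorem}

Two of these, $T^*\PP^2$ and $T^*\PP^3$, are small contractions, and the other six are divisorial. For contractions of compact manifolds no assumption on a grading is needed.

\begin{corollary}\label{cor:compact}
Let $Y$ be a projective irreducible symplectic manifold and $\pi : Y \to X$ a birational morphism onto a normal projective variety. Suppose that $x \in X$ lies on a symplectic leaf of codimension at most six and that $b_2(\pi^{-1}(x)) = 1$. Then, over an analytic neighbourhood of $x$, the map $\pi$ is the product of a polydisc with one of the eight resolutions of Theorem \ref{thm:main}.
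\end{corollary}

Theorem \ref{thm:main} is deduced from a result that holds in every dimension. The \emph{source} of $Y$ is the component $F$ of $Y^{\Cs}$ to which a general point flows as $t \to 0$.

\begin{theorem}\label{thm:types}
Let $\pi$ be a standard elementary symplectic resolution of dimension $2n$, with source $F$. One of the following holds.
\begin{enumerate}
\item[(I)] $F$ is a Fano manifold with $b_2(F) = 1$ and no odd cohomology. The weight one part $N$ of $T_Y|_F$ is a symplectic vector bundle of rank $2(n - \dim F)$, and $H^i(F,N) = 0$ for all $i$. If $N = 0$, then $H^1(F,T_F) = 0$. The pair $(F,N)$ determines $X$.
\item[(II)] $F$ is a point. Put $V = T_F Y$. Another component $S$ of $Y^{\Cs}$ embeds in $\PP(V)$, with isotropic affine cone, so that $V^* \to H^0(S,\cO(1))$ is an isomorphism. If $\dim S = n-1$, then $(V,\omega,S)$ determines $X$.
\end{enumerate}
\end{theorem}

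The eight resolutions correspond to the following data.
\[
\begin{array}{l|c|l}
Y & \text{Type} & \text{Data} \\ \hline
T^*\PP^1,\ T^*\PP^2,\ T^*\PP^3,\ T^*Q^3 & \text{(I)} & F = \PP^1, \PP^2, \PP^3, Q^3 \text{ and } N = 0 \\
\mathsf{Y}(V_5) & \text{(I)} & F = V_5 \text{ and } N = 0 \\
\Hilb^4_0 & \text{(I)} & F = \PP^2 \text{ and } N \text{ stable of rank two, } c_2(N) = 2 \\
\Hilb^3_0 & \text{(II)} & S \subset \PP^3 \text{ the twisted cubic} \\
\mathsf{M}_0(2,2) & \text{(II)} & S = \PP^1 \times \PP^1 \subset \PP^5, \text{ embedded by } \cO(1,2)
\end{array}
\]

\subsection{} Small contractions of symplectic fourfolds were classified by Wierzba and Wi\'sniewski \cite{WW}. Wierzba \cite{Wie} described contractions with one-dimensional fibres, and Andreatta and Wi\'sniewski \cite{AW} studied divisorial contractions of fourfolds. In higher dimensions, the resolvable \emph{isolated} singularities were determined by Brion and Fu \cite{BF} in weight one. Recently Li and Li \cite{LL} determined them in general, building on \cite{CMSB} and on Odaka's theorem \cite{Oda}. We know of no earlier classification of divisorial contractions in dimension six that allows fibres of dimension greater than one.

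The use of the source and of its weight spaces comes from \cite{BF,LL}. What we add is the comparison of $Y$ with its largest cells through local cohomology, and the use of the dual variety of $S$ in type (II).

The variety $\Spec \cO(T^*V_5)$ was studied by Fu and Liu \cite{FL}. They showed that it is symplectic and found its singular locus. They also state, in \cite[\S 1.2.3]{FL}, that it has no symplectic resolution. Proposition \ref{prop:V5} contradicts this last statement: we obtain a resolution from a Slodowy slice in type $E_7$.

\subsection{} Applied to linear quotients, Theorem \ref{thm:main} gives the following, with no appeal to the classification of reflection groups.

\begin{corollary}\label{cor:quot}
Let $G < \Sp_4(\C)$ be a finite group with no non-zero fixed vector and exactly one conjugacy class of symplectic reflections. Then $\C^4/G$ admits a projective symplectic resolution if and only if $G$ is conjugate to $S_3$ acting on $\mathfrak{h} \oplus \mathfrak{h}^*$.
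\end{corollary}

For example, this rules out the binary icosahedral group acting on $\Sym^3 \C^2$, one of the primitive groups asked about in \cite[\S 9]{BS}.

\subsection{} Section two collects what we need about conical resolutions and their cell decompositions. In section three we establish the two types, and derive a numerical constraint in type (II). Sections four and five go through the possible data in dimension at most six, and section six constructs $\mathsf{Y}(V_5)$. The results stated above are proved in section seven. Section eight contains some open questions.

\section{Conical symplectic resolutions}

\subsection{} Throughout, $\pi : Y \to X = \Spec R$ is a projective symplectic resolution of a conical symplectic variety of dimension $2n$, and $\omega$ has weight two. The Poisson bracket therefore has degree $-2$. We use the following known facts.
\begin{enumerate}
\item[(F1)] The $\Cs$-action lifts to $Y$ \cite[Appendix]{Nam}. We have $\cO(Y) = R$ and $H^i(Y,\cO) = 0$ for $i > 0$. The variety $Y$ is homotopy equivalent to $\pi^{-1}(0)$, and has no odd rational cohomology \cite{Kal2}.
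\item[(F2)] Every component of the Hilbert scheme of $Y$ through a smooth complete rational curve has dimension at least $2n-2$ \cite{Ran,Wie}.
\item[(F3)] Let $E$ be an exceptional prime divisor. Then $\pi(E)$ has codimension two. Near a general point of $\pi(E)$, the map $\pi$ is the product of a polydisc with the minimal resolution of a Kleinian singularity. The curves of the fibre that lie in $E$ form one orbit of the monodromy group, which acts by automorphisms of the Dynkin diagram \cite{Wie}.
\item[(F4)] Any two projective symplectic resolutions of $X$ are isomorphic in codimension one. Every divisor on $Y$ that is movable over $X$ becomes semiample on one of them \cite{BCHM,Nam}.
\end{enumerate}

\subsection{Cells} Let $F_0, F_1, \dots$ be the components of $Y^{\Cs}$. They are smooth and projective. Write $T_Y|_{F_j} = \bigoplus_w T_w$ for the weight decomposition. The form $\omega$ identifies $T_w$ with $T_{2-w}^*$. Let $c_j$ be the rank of $T_{<0}$, and let $\eta_j \ge c_j$ be the sum of the absolute values of the negative weights.

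The cell $Y_j = \{ y \mid \lim_{t \to 0} t \cdot y \in F_j \}$ is an affine bundle over $F_j$, locally closed of codimension $c_j$ in $Y$. The cells can be ordered so that every initial union is open, and
\begin{equation}\label{eq:BB}
H^k(Y,\Q) \simeq \bigoplus_j H^{k - 2c_j}(F_j,\Q);
\end{equation}
see \cite{HRV}. The summand $H^0(F_j,\Q)$ is spanned by the class of $\overline{Y}_j$. By (F1), no $F_j$ has odd cohomology. We take $F = F_0$ to be the source, so that $Y_0$ is open.

The next lemma is the usual weight estimate for local cohomology, as in \cite{Tel}. A subscript $k$ denotes the part of degree $k$.

\begin{lemma}\label{lem:local}
Let $U$ be an open union of cells.
\begin{enumerate}
\item Suppose $Y_j$ is closed in $U$. Then $H^i_{Y_j}(U,\cO)_k = 0$ for $k < \eta_j$. For $k = \eta_j$ it equals $H^{i - c_j}(F_j, \det T_{<0})$.
\item Suppose $\eta_j > k$ for every cell outside $U$. Then $H^0(U,\cO)_k = R_k$, and $H^i(U,\cO)_k = 0$ for $i > 0$.
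\end{enumerate}
\end{lemma}

\begin{proof}
The local cohomology sheaf sits in cohomological degree $c_j$. Filter it by order of pole, and push it forward to $F_j$. The result is filtered by the bundles
\[
\Sym^a(T_{>0}^*) \otimes \Sym^b(T_{<0}) \otimes \det T_{<0}, \qquad a, b \ge 0.
\]
For $w > 0$, both $T_w^*$ and $T_{-w}$ have degree $w$. This proves (1). For (2), add the missing cells one at a time and use (F1).
\end{proof}

Along $F$ there are no negative weights, so the only weights are $0$, $1$ and $2$. Thus $T_Y|_F = T_F \oplus N \oplus \Omega_F$, where $N = T_1$ is a symplectic vector bundle.

\begin{lemma}\label{lem:cell}
The $\Cs$-variety $Y_0$ is determined by $F$ and the symplectic bundle $N$. If $N = 0$, then $Y_0 \simeq T^*F$.
\end{lemma}

\begin{proof}
Let $\cA = \bigoplus_k \cA_k$ be the direct image of $\cO_{Y_0}$ on $F$. Locally it is a polynomial algebra over $\cO_F$ on generators of degrees one and two. We have $\cA_1 = N^*$ and an exact sequence
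\[
0 \to \Sym^2 N^* \to \cA_2 \to T_F \to 0,
\]
in which the last map is given by the bracket with $\cA_0 = \cO_F$. The bracket with $\cA_1$ makes $\cA_2$ act on $N^*$ by first order operators that preserve the symplectic form. This action is $\cO_F$-linear in $\cA_2$, because $\{\cA_0,\cA_1\} = 0$. It maps the sequence above to the Atiyah sequence of the symplectic bundle $N^*$, and is an isomorphism on the outer terms. So $\cA_2$ is the Atiyah algebra. Finally, $\cA$ is the quotient of $\Sym(\cA_1 \oplus \cA_2)$ that identifies the two copies of $\Sym^2 \cA_1$.
\end{proof}

\section{The two types of elementary resolution}

In sections three to five, $\pi$ is standard and elementary. By \eqref{eq:BB}, there are two possibilities:
\begin{enumerate}
\item[(I)] $b_2(F) = 1$, and $c_j \ge 2$ for all $j \neq 0$.
\item[(II)] $F$ is a point, and exactly one component, say $F_1$, has $c_1 = 1$.
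\end{enumerate}

\subsection{Type (I)}

\begin{proposition}\label{prop:I}
In type (I), the assertions of Theorem \ref{thm:types}(I) hold, and $R = \cO(Y_0)$.
\end{proposition}

\begin{proof}
The complement of $Y_0$ has codimension at least two, so $R = \cO(Y_0)$. By Lemma \ref{lem:cell}, this ring is determined by $(F,N)$.

Since $X$ is a klt cone, $\operatorname{Proj} R$ is of Fano type, and so is rationally connected \cite{Zha}. Hence $X$, $Y_0$ and $F$ are rationally connected. As $b_2(F) = 1$, the manifold $F$ is Fano.

Every cell outside $Y_0$ has $\eta_j \ge 2$. Apply Lemma \ref{lem:local}(2) with $k = 1$. Since $R_1 = 0$, we get $H^i(F,N^*) = H^i(Y_0,\cO)_1 = 0$ for all $i$, and $N^* \simeq N$.

If $N = 0$, then $-1 \in \Cs$ acts trivially on $Y_0$, hence on $Y$. All weights are then even, and $\eta_j \ge 4$ for $j \neq 0$. Taking $k = 2$ gives $H^1(F,T_F) = H^1(Y_0,\cO)_2 = 0$.
\end{proof}

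\subsection{Type (II)} Here $Y_0$ is a vector space $V$, on which $\Cs$ acts by scalars with weight one. The form $\omega$ has weight two, so it is constant on $V$. Let $D = \overline{Y}_1$. Let $A$ be the set of points whose limit as $t \to \infty$ lies in $F_1$. It is a line bundle over $F_1$, and it meets $Y_1$ transversally along $F_1$.

\begin{proposition}\label{prop:II}
We have $V = Y \setminus D$. The set $A \setminus F_1$ lies in $V \setminus \{0\}$, and this embeds $S := F_1$ in $\PP(V)$. The affine cone $\hS$ is isotropic. Linear functions on $V$ have at most simple poles along $D$, and the restriction map $V^* \to H^0(S,\cO(1))$ is an isomorphism.
\end{proposition}

\begin{proof}
The class of $D$ spans $H^2(Y,\Q)$. The fibre $\pi^{-1}(0)$ is connected and of positive dimension, so it contains a complete curve through $F$. This curve is not in $D$. Therefore $D$ is ample over $X$, and $Y \setminus D$ is affine. The complement of $V$ in $Y \setminus D$ has codimension at least two. Since $V$ is also affine, that complement is empty.

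Near $F_1$ we have $D = Y_1$, so $A \setminus F_1 \subset V \setminus \{0\}$. The action on $V \setminus \{0\}$ is free. Hence the negative weight along $F_1$ is $-1$, and $F_1 = (A \setminus F_1)/\Cs$ embeds in $\PP(V)$, with $T_{-1} = \cO(1)$. The form $\omega$ vanishes on $A$, because $\omega$ has positive weight and the weights on $A$ are non-positive.

The set $U = Y_0 \cup Y_1$ is open, and all other cells have $\eta_j \ge 2$. By Lemma \ref{lem:local}, the degree one part of the local cohomology sequence of $Y_1 \subset U$ is
\[
0 = R_1 \to V^* \to H^0(F_1,T_{-1}) \to H^1(U,\cO)_1 = 0.
\]
Here $H^0(F_1,T_{-1})$ is the space of polar parts of order one. The middle map takes a linear function to its polar part, which is the same as its restriction to $A \setminus F_1$.
\end{proof}

For $0 \neq v \in \hS$, write $T_v \subset V$ for the tangent space of $\hS$ at $v$. From now on $T_v$ has this meaning whenever $v$ is a vector or a point of $S$.

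\begin{lemma}\label{lem:lines}
For all $0 \neq v \in \hS$ and $p \in T_v^{\perp}$, the affine line $p + \C v$ is contracted by $\pi$.
\end{lemma}

\begin{proof}
The closure $C_v$ of $\C v$ in $Y$ is a smooth complete rational curve, and it meets $D$ once, transversally. Let $\mathcal{K}$ be a component of the Hilbert scheme containing all the $C_v$. It is $\Cs$-stable. A general member $C$ of $\mathcal{K}$ meets $D$ once, transversally, at a point of $Y_1$. Linear functions have at most a simple pole there, so $C \cap V$ is an affine line $p + \C v$.

We claim that $v \in \hS$. Let $u$ be a local equation for $Y_1$, homogeneous of degree $-1$, and let $x$ be the identity map of $V$. Then $ux$ is a regular $\Cs$-invariant map to $V$. On $Y_1$ it therefore factors through $F_1$, where it takes values in $\hS \setminus \{0\}$. Its value at $C \cap D$ is the direction of $C$, which proves the claim.

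Now let $(p,v)$ vary in a one-parameter family inside $\mathcal{K}$. Contracting $\omega$ with the variation gives a regular one-form on $C \simeq \PP^1$, which must vanish. On the affine part, with coordinate $\tau$, this form is $\omega(\dot p + \tau \dot v, v)\, d\tau$. Hence $\omega(\dot p, v) = 0$. For the family given by the $\Cs$-action, this says that $\omega(p,v) = 0$. Differentiating the last identity gives $\omega(p,\dot v) = 0$ for every family. As $\mathcal{K}$ dominates $S$, we conclude that $p \in T_v^{\perp}$.

The lines $p + \C v$ with $p \in T_v^\perp$ form an irreducible family of dimension
\[
\dim S + (2n - \dim S - 2) = 2n - 2.
\]
By (F2), a dense set of them comes from $\mathcal{K}$. Every element of $R$ is constant on those lines, and so, by continuity, on all of them.
\end{proof}

For $0 \neq x \in V$, let $H_x$ be the hyperplane section $\{\omega(x,-) = 0\}$ of $S$. It is singular at $[v]$ exactly when $x \in T_v^{\perp}$. So the lines of Lemma \ref{lem:lines} sweep out the cone over the dual variety $S^{\vee}$. When $H_x$ has isolated singularities, let $\mu(H_x)$ be the sum of their Milnor numbers.

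\begin{proposition}\label{prop:nu}
Suppose that $S^{\vee}$ is a hypersurface. Let $v \in \hS$ and $p \in T_v^{\perp}$ be general. Then $H_{p + \tau v}$ has isolated singularities for every $\tau \in \C$, and
\[
\nu := \sum_{\tau \in \C} \big( \mu(H_{p + \tau v}) - 1 \big) \in \{0,1\}.
\]
\end{proposition}

\begin{proof}
The closure $E$ in $Y$ of the cone over $S^{\vee}$ is an exceptional prime divisor. The closure $C$ of $p + \C v$ is a component of the fibre over a general point of $\pi(E)$. This fibre is a curve. So only finitely many contracted lines pass through a point $x = p + \tau v$, and $H_x$ has isolated singularities. By Dimca's theorem \cite{Dim}, $\mu(H_x)$ is the multiplicity of $S^{\vee}$ at $[x]$, which is the multiplicity of $E$ at $x$.

By (F3), that multiplicity is the number of curves of the fibre that lie in $E$ and pass through $x$. These curves span a subgraph of a tree, and the subgraph is vertex-transitive. So each vertex has at most one neighbour in it. Thus $E$ is smooth along $C$, except for at most one point of multiplicity two.
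\end{proof}

\subsection{} We say that $S$ is \emph{Legendrian} if $\dim S = n-1$, that is, if $\hS$ is Lagrangian.

\begin{proposition}\label{prop:unique}
If $S$ is Legendrian, then the subring $R \subset \C[V]$ depends only on $(V,\omega,S)$. Moreover, $R_2$ is the space of quadrics containing $S$.
\end{proposition}

\begin{proof}
Along $F_1$, the weights $-1$ and $3$ occur once, and the weights $0$ and $2$ occur $n-1$ times. This accounts for all the weights. At a point of $F_1$, choose homogeneous local coordinates $u$, $y_i$, $p_i$, $w$ of degrees $-1,0,2,3$. Then $D = \{u = 0\}$ and $A = \{p = w = 0\}$. A homogeneous polynomial $f \in \C[V]$ of degree $k$ has an expansion
\[
f = \sum_{b,c} f_{b,c}(y)\, u^{2|b| + 3c - k} p^b w^c .
\]
It lies in $R$ if and only if it has no pole along $D$, which means that $f_{b,c} = 0$ whenever $2|b| + 3c < k$.

Work in the local ring of $V$ at the generic point of $\hS$. Let $I = (p,w)$ be the maximal ideal, and put $J = (w) + I^2$. The condition above says that
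\[
f \in \sum_{2b + 3c \ge k} I^b J^c .
\]
For $k = 2$, this reads $f \in I$.

It remains to describe $J$ intrinsically. Since $\hS$ is Lagrangian, taking Hamiltonian vector fields identifies $I/I^2$ with the rational vector fields on $\hS$. The function $\{w,y_i\}$ is regular of degree one, so it vanishes on $A$. Therefore the Hamiltonian field of $w$ along $A$ is a multiple of $\partial_u$. So $J/I^2$ is the line spanned by the Euler field $-u\partial_u$.
\end{proof}

\section{Type (I) in dimension at most six}

\begin{proposition}\label{prop:listI}
In type (I) with $n \le 3$, either $N = 0$ and $F$ is one of $\PP^1, \PP^2, \PP^3, Q^3, V_5$, or $F = \PP^2$ and $N$ is stable of rank two with $c_1 = 0$ and $c_2 = 2$. The last pair is unique up to isomorphism.
\end{proposition}

\begin{proof}
Since $N$ is symplectic, $c_1(N) = 0$.

If $\dim F = 1$, then $F = \PP^1$ and $\operatorname{rk} N = \chi(N) = 0$.

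If $\dim F = 2$, then $F = \PP^2$ and $N$ has rank zero or two. In the second case, $H^0(N) = 0$ says that $N$ is stable, and $0 = \chi(N) = 2 - c_2(N)$. Such bundles correspond bijectively, through their jumping lines, to the smooth conics in the dual plane \cite{Bar}. They therefore form one orbit under $\mathsf{PGL}_3$. The symplectic form on $N$ is unique up to a scalar, which can be absorbed by an automorphism of $N$.

If $\dim F = 3$, then $N = 0$. The Fano threefolds with $b_2 = 1$ and $b_3 = 0$ are $\PP^3$, $Q^3$, $V_5$ and the threefolds $V_{22}$ of index one and degree $22$ \cite{IP}. For these, Riemann--Roch gives $\chi(T_F) = \frac{1}{2}(-K_F)^3 - 17$, and $H^i(T_F) = 0$ for $i \ge 2$ by Nakano vanishing. For $V_{22}$ we get $\chi(T_F) = -6$. Hence $H^1(T_F) \neq 0$, which Proposition \ref{prop:I} excludes.
\end{proof}

\section{Type (II) in dimension at most six}

Here $S$ spans $\PP(V) = \PP^{2n-1}$, is linearly normal, and has $b_1(S) = 0$ and $\dim S \le n-1$. If $n \le 3$, then $S$ is a curve in $\PP^3$, a curve in $\PP^5$, or a Legendrian surface in $\PP^5$. The dual variety of a smooth non-linear curve or surface is a hypersurface, so Proposition \ref{prop:nu} applies in each case.

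\subsection{Curves} If $S$ is a curve, it is the rational normal curve of degree $2n-1$.

\begin{lemma}\label{lem:quintic}
The curve $S$ is not a rational normal quintic.
\end{lemma}

\begin{proof}
Suppose that it is, and let $\gamma(s)$ parametrize $\hS$ up to scale, with $v = \gamma(0)$. The sections $H_x$ are the binary quintics $\omega(x,\gamma(s))$. As $p$ ranges over $T_v^{\perp}$, we obtain all quintics of the form $s^2 Q_p(s)$. Differentiating $\omega(\gamma,\gamma') = 0$ gives $\omega(\gamma,\gamma'') = 0$. So $H_v = s^2 Q_v(s)$ with $Q_v(0) = 0$.

For general $p$, the map $\tau = -Q_p/Q_v : \PP^1 \to \PP^1$ has degree three and sends $0$ to $\infty$. Its total ramification is four, and at most two of this lies over $\infty$. The ramification over finite values of $\tau$ is exactly $\nu$. Hence $\nu \ge 2$, contradicting Proposition \ref{prop:nu}.
\end{proof}

\subsection{Legendrian surfaces} Let $S \subset \PP^5$ be a smooth non-linear Legendrian surface. We use the cubic form of $S$, as in \cite{LM}. Near any non-zero point, we can write $V = W \oplus W^*$ so that $\hS$ is parametrized by $\gamma(q) = (q,\Phi'(q))$. Here $\Phi$ is a function on an open subset of $W = \C^3$, homogeneous of degree two. Put $P = \Phi'''(q)$. Then $P(q,-,-) = 0$, so $P$ is a binary cubic on $W/\C q$. With a suitable sign for $\omega$, Taylor's formula gives
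\begin{equation}\label{eq:taylor}
\begin{aligned}
\omega(\gamma(q),\gamma(q + \epsilon)) &= -\tfrac{1}{6} P(\epsilon,\epsilon,\epsilon) + O(\epsilon^4), \\
\omega(d\gamma_q(a),\gamma(q + \epsilon)) &= \tfrac{1}{2} P(a,\epsilon,\epsilon) + O(\epsilon^3).
\end{aligned}
\end{equation}
The tangent plane is stationary in the direction $b$ exactly when $P(b,-,-) = 0$.

\begin{lemma}\label{lem:generic}
Suppose that $S$ is not covered by lines. At a general point $v \in S$:
\begin{enumerate}
\item The cubic $P$ has three distinct roots.
\item There is no $v' \in S \setminus \{v\}$ with $v \in \PP(T_{v'})$ or $v' \in \PP(T_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Gauss map of a smooth non-linear projective variety is generically finite. So, at a general point, $P$ is neither zero nor a cube. Suppose it has a double root on an open set. Then there is a vector field $a(q) \notin \C q$ with $P(a,a,-) = 0$, and the kernel of $P(a,-,-)$ is spanned by $a$ and $q$. Differentiating, we find that for all $b,c \in W$,
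\[
\Phi^{(4)}(b,a,a,c) + 2P(\partial_b a,a,c) = 0.
\]
Taking $c = a$ gives $\Phi^{(4)}(a,a,a,-) = 0$. Taking $b = a$ then gives $P(\partial_a a,a,-) = 0$. So $\partial_a a$ lies in the span of $a$ and $q$. Along an integral curve of $a$, the second derivative of $\gamma$ is $d\gamma(\partial_a a) + (0,P(a,a,-))$. This lies in the span of $\gamma$ and its first derivative. Thus the integral curves are lines in $S$, a contradiction.

(2) Otherwise there is an irreducible surface of pairs $(v,v')$, with $v \neq v'$ and $v \in \PP(T_{v'})$, that dominates one of the factors of $S \times S$. On this surface, write locally $v' = \gamma(q)$ and $v = d\gamma_q(a)$, with $a \notin \C q$. Since $\hS$ is isotropic,
\[
0 = \omega(v,dv) = \pm P(a,a,dq).
\]
If $v'$ sweeps out $S$, this contradicts (1). If $v'$ is constant, then $S$ lies in a plane, which is false.

So $v'$ moves along a curve $B$. For fixed $v'$, the point $v$ moves along a curve $\Gamma \subset \PP(T_{v'})$, and these curves cover $S$. They are therefore not lines, and the direction of $a$ in $W/\C q$ varies along $\Gamma$. It follows that $P(-,-,b) = 0$ for $b$ tangent to $B$. The tangent plane is then constant along $B$. It contains every $\Gamma$, and so contains $S$, which is again false.
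\end{proof}

\begin{proposition}\label{prop:ruled}
If a Legendrian surface $S \subset \PP^5$ arises in type (II), then it is covered by lines.
\end{proposition}

\begin{proof}
Suppose not. We compute $\nu$ from the pencil spanned by $H_p$ and $H_v$, for general $v$ and general $p \in T_v^{\perp} = T_v$. Let $h$ be the hyperplane class, and let $c_1,c_2$ be the Chern classes of $S$.

By Lemma \ref{lem:generic} and \eqref{eq:taylor}, the curve $H_v$ has an ordinary triple point at $v$ and is smooth elsewhere. So $\mu(H_v) = 4$. The tangent cone of $H_p$ at $v$ is a general polar of $P$, which has no factor in common with $P$. So $H_p$ and $H_v$ meet at $v$ with multiplicity six. By Lemma \ref{lem:generic}(2), the system $\{H_p\}_{p \in T_v}$ has no base point other than $v$. The remaining intersections are therefore transverse, by Bertini's theorem. Hence the pencil has $h^2 - 5$ distinct base points.

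The incidence surface $\widetilde{S} \subset S \times \PP^1$ of the pencil thus has Euler number $c_2 + h^2 - 5$. A hyperplane section $H$ with isolated singularities has Euler number $c_1h - h^2 + \mu(H)$, and the general member of the pencil has $\mu = 1$. Projecting $\widetilde{S}$ to $\PP^1$, we obtain
\[
c_2 + h^2 - 5 = 2(c_1h - h^2 + 1) + 3 + \nu .
\]
That is, $\nu = c_2 - 2c_1h + 3h^2 - 10$.

The spaces $T_v$ form a Lagrangian subbundle $\widehat{T}$ of $V \otimes \cO_S$. The quotient is $\widehat{T}^*$, so $\operatorname{ch}_2(\widehat{T}) = 0$. Since $\operatorname{ch}(\widehat{T}) = e^{-h}(1 + \operatorname{ch} T_S)$, this says that $3h^2 - 2c_1h = 2c_2 - c_1^2$. With Noether's formula, we get
\[
\nu = 3c_2 - c_1^2 - 10 = 4c_2 - 12\chi(\cO_S) - 10 \equiv 2 \pmod 4 .
\]
This contradicts Proposition \ref{prop:nu}.
\end{proof}

\begin{proposition}\label{prop:listII}
In type (II) with $n \le 3$, the variety $S$ is the twisted cubic in $\PP^3$, or $\PP^1 \times \PP^1$ embedded in $\PP^5$ by $\cO(1,2)$. In both cases $S$ is Legendrian, and $\omega$ is determined by $S$ up to a scalar.
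\end{proposition}

\begin{proof}
By Lemma \ref{lem:quintic} and Proposition \ref{prop:ruled}, $S$ is the twisted cubic or a smooth surface covered by lines. Such a surface is a scroll over a curve, and the curve is rational because $b_1(S) = 0$. By linear normality, $S$ is then a rational normal scroll of degree four.

In both cases $S$ is Legendrian and its ideal is generated by quadrics. We now follow \cite{Buc}. The Hamiltonian vector fields of these quadrics are linear, and they span $T_v$ at every $0 \neq v \in \hS$. So a connected subgroup of $\Sp(V)$ acts transitively on $S$. This forces the scroll to be $\PP^1 \times \PP^1$. The subgroup then contains the image of $\SL_2$, respectively of $\SL_2 \times \SL_2$. These act irreducibly on $V$, so $\omega$ is unique up to a scalar.
\end{proof}

\section{The quintic del Pezzo threefold}

Recall that $V_5$ is the intersection of $\operatorname{Gr}(2,5) \subset \PP^9$ with three general hyperplanes. We grade $\cO(T^*V_5)$ by twice the degree along the fibres.

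\begin{proposition}\label{prop:V5}
The variety $Z = \Spec \cO(T^*V_5)$ has a standard elementary symplectic resolution $\mathsf{Y}(V_5)$.
\end{proposition}

\begin{proof}
\emph{Step 1: $T^*V_5$ is open in a conical symplectic resolution.} Let $G$ be the adjoint group of type $E_7$, with simple roots $\alpha_1,\dots,\alpha_7$ numbered as in Bourbaki. Let $h = 2\varpi_5^{\vee}$, and let $\mathfrak{g} = \bigoplus \mathfrak{g}_i$ be the corresponding grading. This $h$ is the weighted Dynkin diagram of the orbit $A_3 + A_2 + A_1$, which has dimension $100$ \cite{CM}. So a general $e \in \mathfrak{g}_2$ lies in that orbit and belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$.

Let $P$ be the standard maximal parabolic subgroup attached to $\alpha_4$, and $\mathfrak{n}$ its nilradical. Then $T^*(G/P) = G \times_P \mathfrak{n}$ has dimension $106$. Let $W \subset T^*(G/P)$ be the preimage of the Slodowy slice $e + \mathfrak{g}^f$. It is smooth and symplectic, of dimension six. Each of its components is a projective symplectic resolution of a conical variety, of weight two for the action
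\[
t \cdot (gP,x) = \big(t^{-h} gP,\ t^2 \operatorname{Ad}(t^{-h})x\big).
\]

The centralizer $G_0$ of $h$ has type $A_4 + A_2$. We have $\mathfrak{g}_2 \simeq \Lambda^2 \C^5 \otimes \C^3$ and $G_0/(G_0 \cap P) \simeq \operatorname{Gr}(2,5)$. The roots of $\mathfrak{g}_2$ that do not lie in $\mathfrak{n}$ are
\[
\alpha_5, \qquad \alpha_5 + \alpha_6, \qquad \alpha_5 + \alpha_6 + \alpha_7 .
\]
So $\mathfrak{g}_2/(\mathfrak{g}_2 \cap \mathfrak{n})$ induces the bundle $\cO(1)^{\oplus 3}$ on $\operatorname{Gr}(2,5)$, and $e$ gives a general section of it. The zero locus of this section is
\[
\{ gP \mid g \in G_0,\ e \in \operatorname{Ad}(g)\mathfrak{n} \} \simeq V_5 .
\]
The corresponding points $(gP,e)$ lie in $W^{\Cs}$. Since $V_5$ has dimension three, the weights along it are $0,0,0,2,2,2$. It is therefore the source of a component of $W$. By Lemma \ref{lem:cell}, that component contains $T^*V_5$ as an open subset.

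\emph{Step 2: $Z$ has a symplectic resolution.} Consider conical symplectic resolutions $\pi : Y \to X$ with an invariant open subset $U$ that is equivariantly isomorphic to the complement, in $T^*V_5$, of a closed subset of codimension at least two. They exist by Step 1. Choose one for which $Y \setminus U$ contains as few prime divisors as possible. We claim that all of these divisors are exceptional.

Suppose that $D \subset Y \setminus U$ is a prime divisor that is not exceptional. Then $\cO(D)$ is generated by global sections away from $D$, and also at the generic point of $D$. So $D$ is movable. By (F4), its transform $D'$ is semiample on another resolution $Y'$. A multiple of $D'$ is pulled back from an ample effective divisor $D''$ on the corresponding model $X'$ over $X$. The variety $X' \setminus D''$ is affine, and $Y' \setminus D' \to X' \setminus D''$ is a projective symplectic resolution. It is conical, because its ring of functions is a graded subring of $\cO(T^*V_5)$. It has one boundary divisor fewer than $Y$, which is a contradiction.

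As $X$ is normal, the claim gives $\cO(X) = \cO(U) = \cO(T^*V_5)$. So $Y$ resolves $Z$. It is standard because all degrees are even.

\emph{Step 3: $b_2(Y) = 1$.} We use two facts. First, the singular locus of $Z$ is irreducible of codimension two, with transverse type $A_2$ \cite[\S 1.2.3]{FL}. Second, let $\ell \subset V_5$ be a general line. The sections of $\Omega_{V_5}|_{\ell}$ are complete curves $\widetilde{\ell} \subset T^*V_5$. As $\ell$ varies, they sweep out a prime divisor $E$, whose projectivization has class $3\zeta - H$ \cite{HLS}. Here $\zeta$ is the tautological class and $H$ is the hyperplane class. In particular $E \cdot \widetilde{\ell} = -1$.

Over the generic point of the singular locus of $Z$, the variety $T^*V_5$ is open in the minimal resolution. If $E$ contained only one of the two curves of the $A_2$ fibre, we would have $E \cdot \widetilde{\ell} = -2$. So it contains both, and its closure is the only exceptional divisor of $Y$. By Step 2, $Y \setminus U$ therefore contains no divisor. Hence $b_2(Y) = b_2(T^*V_5) = 1$.
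\end{proof}

Steps 1 and 2, which show that a resolution exists, do not use \cite{FL}. Note also that $T_{V_5}$ is not nef, so $T^*V_5$ itself is not proper over $Z$.

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:types}} This is the combination of Propositions \ref{prop:I}, \ref{prop:II} and \ref{prop:unique}.

\subsection{Proof of Theorem \ref{thm:main}} By Theorem \ref{thm:types} and Propositions \ref{prop:listI} and \ref{prop:listII}, there are at most eight possibilities for the graded ring $R$. Five of them are $\cO(T^*F)$, for $F = \PP^1,\PP^2,\PP^3,Q^3,V_5$. These have no elements of odd degree, and $\dim R_2 = h^0(T_F)$ equals $3,8,15,10,3$ respectively. The first four occur as Springer resolutions, and the fifth occurs by Proposition \ref{prop:V5}.

We match the other three cases with the known examples.
\begin{itemize}
\item For $\Hilb^3_0$ we have $R_3 \neq 0$. So it is the four-dimensional case of type (II).
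\item For $\Hilb^4_0$ we have $R_3 \neq 0$ and $\dim R_2 = 3$. The six-dimensional case of type (II) has $\dim R_2 = 6$, by Proposition \ref{prop:unique}. So $\Hilb^4_0$ is the case $F = \PP^2$, $N \neq 0$.
\item For $\mathsf{M}_0(2,2)$, the ADHM description gives $R_1 = 0$ and $R_2 = \mathfrak{sl}_2 \oplus \mathfrak{sl}_2$. No other six-dimensional case has $\dim R_2 = 6$, so this is the case of type (II).
\end{itemize}
Thus all eight rings occur, and they are distinct.

It remains to recover $Y$ from $X$. By (F4), and since $b_2(Y) = 1$, the variety $X$ has at most two projective symplectic resolutions, with opposite ample classes. If there is an exceptional divisor $E$, then $-E$ is ample on every resolution, so there is only one. Otherwise $X$ is the minimal nilpotent orbit closure of $\mathfrak{sl}_3$ or $\mathfrak{sl}_4$. Its two resolutions are then exchanged by transposition. \qed

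\subsection{Proof of Corollary \ref{cor:compact}} Namikawa and Odaka \cite[Theorems 1.1 and 1.4]{NO} show that $(X,x)$ is analytically isomorphic to $(C,0)$, where $C = \Spec R$ is the metric tangent cone at $x$ of the singular Ricci-flat metric; see also \cite[Corollary 1.3]{Oda}. This $C$ is a conical symplectic variety. Its smooth locus is a hyperk\"ahler cone, with radius $r$, on which an algebraic symplectic form $\omega$ is parallel. Homogeneity in $r$ grades $R$ by non-negative real numbers, and $\omega$ has weight two.

\emph{The degrees are integers.} Let $\mathcal{H}_a$ be the space of harmonic functions on the smooth locus that are homogeneous of degree $a$ and locally bounded on $C$. The cone $C$ is a non-collapsed limit of Ricci-flat manifolds, and its singular set has capacity zero \cite{DS}. So the elements of $\mathcal{H}_a$ are harmonic on all of $C$. They are therefore locally Lipschitz, and $\mathcal{H}_a$ is finite dimensional \cite{CC,Din}.

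The Killing fields $I(r\partial_r)$, $J(r\partial_r)$, $K(r\partial_r)$ have norm $r$ and commute with dilations. Hence they preserve $\mathcal{H}_a$. They span $\mathfrak{sp}(1)$, so the eigenvalues of $I(r\partial_r)$ on $\mathcal{H}_a$ lie in $i\mathbf{Z}$. On $R_a \subset \mathcal{H}_a$ this field acts by $ia$. Thus $R_a = 0$ unless $a$ is an integer.

\emph{The linear functions split off.} Let $0 \neq f \in R_1$. By \cite[Theorem 1.1]{Oda}, the form $df$ is parallel, and hence so is the Hamiltonian field $\xi_f$. The Hermitian dual of $\xi_f$ is a parallel holomorphic one-form. It equals $dg$, where $g \in R_1$ is its contraction with the Euler field. Then $\{f,g\} = \pm|\xi_f|^2 \neq 0$. So the bracket is non-degenerate on $R_1$.

The Hamiltonian fields of $R_1$ are locally nilpotent. It follows that $C = \C^{2k} \times C'$, where $C'$ has no functions of degree one. The vertex of $C'$ is a symplectic leaf, so $\dim C' \le 6$.

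\emph{The resolution extends to the cone.} Let $Y_C \to C$ be a $\Q$-factorial terminalization. By \cite[Appendix]{Nam}, it is $\Cs$-equivariant and is analytically $\Q$-factorial near the central fibre, and line bundles near that fibre extend to $Y_C$. Over a neighbourhood of $0$, the spaces $Y$ and $Y_C$ are isomorphic in codimension one. So an ample class on $Y$ gives a movable class on $Y_C$. Its ample model \cite{BCHM} agrees with $Y$ near $0$, and is therefore a projective symplectic resolution of $C$.

The translations of $\C^{2k}$ lift to this resolution. It is thus the product of $\C^{2k}$ with a standard resolution $Y' \to C'$. Since $b_2(Y') = b_2(\pi^{-1}(x)) = 1$, Theorem \ref{thm:main} applies. \qed

\subsection{Proof of Corollary \ref{cor:quot}} A projective symplectic resolution of $\C^4/G$ is standard. It is elementary because $b_2$ is the number of conjugacy classes of symplectic reflections \cite{Kal1}. It is not small, because $\C^4/G$ is $\Q$-factorial. By Theorem \ref{thm:main}, there is a graded isomorphism $\C^4/G \simeq (\mathfrak{h} \oplus \mathfrak{h}^*)/S_3$. It lifts to the universal covers of the smooth loci, and the lift is a linear isomorphism that conjugates $G$ to $S_3$. Conversely, $\Hilb^3_0$ resolves the quotient by $S_3$. \qed

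\section{Questions}

\subsection{} Theorem \ref{thm:types} and Proposition \ref{prop:nu} hold in every dimension. What is special to dimension six is that the relevant Fano manifolds and isotropic varieties can be listed.

\begin{question}
What are the standard elementary symplectic resolutions of dimension eight?
\end{question}

The two varieties of Proposition \ref{prop:listII} are the varieties of lines through a point of the adjoint varieties of $G_2$ and $B_3$.

\begin{question}
In type (II), is a Legendrian $S$ always homogeneous?
\end{question}

\subsection{} Compactness enters the proof of Corollary \ref{cor:compact} only to show that the degrees are integers, since the cone itself exists in general by \cite{Oda}. Integrality is predicted for all symplectic singularities by \cite[Conjecture 4.11]{NO}. Granting this, the corollary holds for every projective symplectic resolution. In the other direction, we do not know whether the whole list is needed in the compact case.

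\begin{question}
Does $\mathsf{Y}(V_5)$ occur as the local model of a contraction of a projective irreducible symplectic sixfold?
\end{question}

\begin{thebibliography}{CMSB}

\bibitem[AW]{AW} M. Andreatta and J. Wi\'sniewski, \emph{4-dimensional symplectic contractions}, Geom. Dedicata 168 (2014).

\bibitem[Bar]{Bar} W. Barth, \emph{Moduli of vector bundles on the projective plane}, Invent. Math. 42 (1977).

\bibitem[BS]{BS} G. Bellamy and T. Schedler, \emph{On the (non)existence of symplectic resolutions for imprimitive symplectic reflection groups}, arXiv:1309.3558.

\bibitem[BST1]{BST1} G. Bellamy, J. Schmitt and U. Thiel, \emph{Towards the classification of symplectic linear quotient singularities admitting a symplectic resolution}, Math. Z. 300 (2022).

\bibitem[BST2]{BST2} G. Bellamy, J. Schmitt and U. Thiel, \emph{On parabolic subgroups of symplectic reflection groups}, Glasg. Math. J. 65 (2023).

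\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BF]{BF} M. Brion and B. Fu, \emph{Symplectic resolutions for conical symplectic varieties}, Int. Math. Res. Not. (2015).

\bibitem[Buc]{Buc} J. Buczy\'nski, \emph{Legendrian subvarieties of projective space}, Geom. Dedicata 118 (2006).

\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below III}, J. Differential Geom. 54 (2000).

\bibitem[CMSB]{CMSB} K. Cho, Y. Miyaoka and N. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002).

\bibitem[CM]{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[Dim]{Dim} A. Dimca, \emph{Milnor numbers and multiplicities of dual varieties}, Rev. Roumaine Math. Pures Appl. 31 (1986).

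\bibitem[Din]{Din} Y. Ding, \emph{Heat kernels and Green's functions on limit spaces}, Comm. Anal. Geom. 10 (2002).

\bibitem[DS]{DS} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, I, Acta Math. 213 (2014); II, J. Differential Geom. 107 (2017).

\bibitem[FL]{FL} B. Fu and J. Liu, \emph{Symplectic singularities arising from algebras of symmetric tensors}, arXiv:2409.07264.

\bibitem[HRV]{HRV} T. Hausel and F. Rodriguez Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque 370 (2015).

\bibitem[HLS]{HLS} A. H\"oring, J. Liu and F. Shao, \emph{Examples of Fano manifolds with non-pseudoeffective tangent bundle}, J. Lond. Math. Soc. 106 (2022).

\bibitem[IP]{IP} V. Iskovskikh and Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[Kal1]{Kal1} D. Kaledin, \emph{McKay correspondence for symplectic quotient singularities}, Invent. Math. 148 (2002).

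\bibitem[Kal2]{Kal2} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KMP]{KMP} J. Kamnitzer, M. McBreen and N. Proudfoot, \emph{The quantum Hikita conjecture}, Adv. Math. 390 (2021).

\bibitem[LM]{LM} J. M. Landsberg and L. Manivel, \emph{Legendrian varieties}, Asian J. Math. 11 (2007).

\bibitem[LL]{LL} D. Li and Y. Li, \emph{Isolated symplectic singularities admitting symplectic resolutions}, arXiv:2611.04630.

\bibitem[Nak]{Nak} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem[Nam]{Nam} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008). For a correction to the appendix, see the reference in \cite[Remark 2.2]{LL}.

\bibitem[NO]{NO} Y. Namikawa and Y. Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv:2503.15791.

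\bibitem[Oda]{Oda} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[Ran]{Ran} Z. Ran, \emph{Hodge theory and deformations of maps}, Compositio Math. 97 (1995).

\bibitem[Tel]{Tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem[Wie]{Wie} J. Wierzba, \emph{Contractions of symplectic varieties}, J. Algebraic Geom. 12 (2003).

\bibitem[WW]{WW} J. Wierzba and J. Wi\'sniewski, \emph{Small contractions of symplectic 4-folds}, Duke Math. J. 120 (2003).

\bibitem[Zha]{Zha} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
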